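\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{remark}{Remark}
\newcommand{\bom}{\bar\omega}
\newcommand{\bl}{\bar\lambda}
\newcommand{\unit}[1]{\langle #1\rangle}

\title{Multi-Source Directed Reachability in Subquadratic Time\\ via Sparse Matrix Multiplication Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G=(V,E)$ be a digraph with $n$ vertices and $m=\Theta(n^\mu)$ edges, and let $S$ be a set of $n^\sigma$ sources. The $S\times V$-\emph{direachability problem} asks which vertices can be reached from each source. Elkin and Trehan solved it in $\tilde O(n^{(1+\mu+2\omega(\sigma))/3})$ time, where $\omega(\sigma)$ is the exponent of multiplying an $n^\sigma\times n$ matrix by an $n\times n$ matrix. After the work of Kogan and Parter and of Saha, Xu and Ye, the best exponent stated for the problem is $\min\{\mu+\sigma,\omega(\sigma)\}$. When $\mu+\sigma\ge2$, no progress on dense matrix multiplication can bring it below $2$.

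We show that for \emph{every} $\mu<2$ there is an $\epsilon>0$ such that reachability from $n^{1/2+\epsilon}$ sources can be computed deterministically in $\tilde O(n^{2-\epsilon})$ time. Through an equivalence of Abboud, Bringmann, Fischer and K\"unnemann, it follows that for some $\epsilon'>0$, Boolean matrices with $M$ nonzero entries in the input and the output can be multiplied in $O(M^{4/3-\epsilon'})$ time.

Our algorithm prunes a recursive matrix multiplication, as Alman and Vassilevska Williams do. That approach was previously confined to $\sigma<0.173$. We extend it past $\sigma=1/2$ by showing that the recent proofs of $\omega\le9/4$ and $\omega(1/2)=2$ can be carried out while almost preserving the sparsity of one operand.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Our Results}

Let $G=(V,E)$ be a digraph with $n$ vertices and $m=\Theta(n^\mu)$ edges, $1\le\mu\le2$, and let $S\subseteq V$ consist of $n^\sigma$ \emph{sources}. We wish to decide, for all $s\in S$ and $v\in V$, whether $G$ has a path from $s$ to $v$. Following Elkin and Trehan~\cite{ET24}, we call this the $S\times V$-\emph{direachability problem}.

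One graph search per source takes $O(n^{\mu+\sigma})$ time, and the transitive closure takes $n^{\omega+o(1)}$ time. Elkin and Trehan combined shortcuts with rectangular matrix multiplication and obtained the exponent $(1+\mu+2\omega(\sigma))/3$. Kogan and Parter~\cite{KP26} and Saha, Xu and Ye~\cite{SXY26} lowered it to $\omega(\sigma)$, which is optimal for dense graphs. The bounds on $\omega(\sigma)$ have since improved as well. Extending OpenAI's proof of $\omega\le9/4$~\cite{Ope26}, Uzna\'nski~\cite{Uzn26} showed that
\begin{equation}\label{eq:curve}
\omega(\sigma)\le\bom(\sigma):=
\begin{cases}
2,&0\le\sigma\le1/2,\\
1+\sigma+\frac1{4\sigma},&\sigma\ge1/2.
\end{cases}
\end{equation}
Thus $\sqrt n$ sources can be handled in $n^{2+o(1)}$ time. However, these bounds are no better for a graph with $n^{3/2}$ edges than for a graph with $n^2$ edges, although the input and the output then have size only $O(n^{3/2})$.

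We show that any polynomial sparsity gives a polynomial saving. Specifically, if $m=O(n^{2-\delta})$ for a constant $0<\delta\le1$, then our algorithm handles $n^{1/2+\epsilon}$ sources in time
\[
\tilde O(n^{2-\epsilon}),\qquad\text{where }\epsilon=\Omega\!\left(\frac{\delta^4}{\ln^{12}(e/\delta)}\right)
\]
(Theorem~\ref{thm:main}). The algorithm is deterministic and the bound is unconditional. In particular, for every $0<\sigma\le1/2$ and every $\mu\in[2-\sigma,2)$, our exponent is strictly smaller than $\min\{\mu+\sigma,\omega(\sigma)\}$. This would remain true if $\omega$ turned out to be $2$. Table~\ref{tab:compare} shows the case of $\sqrt n$ sources.

\begin{table}[ht]
\centering\small
\begin{tabular}{c|c|c|c|c}
$\mu$ & Graph search & \cite{ET24} & \cite{KP26,SXY26} & Theorem~\ref{thm:main}\\\hline
$1.5$ & $\mathbf 2$ & $2.167$ & $\mathbf 2$ & $<2$\\
$1.75$ & $2.25$ & $2.25$ & $\mathbf 2$ & $<2$\\
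$1.9$ & $2.4$ & $2.3$ & $\mathbf 2$ & $<2$\\
$2-\delta$ & $5/2-\delta$ & $(7-\delta)/3$ & $\mathbf 2$ & $2-\Omega(\delta^4/\ln^{12}(e/\delta))$
\end{tabular}
\caption{Exponents for $|S|=\sqrt n$ and $0<\delta\le1/2$. Earlier algorithms are evaluated with $\omega(1/2)=2$, and the best earlier exponents are in bold.}
\label{tab:compare}
\end{table}

The result comes from a trade-off that holds for all $0\le\sigma\le1$ (Theorem~\ref{thm:tradeoff}). For every sufficiently small constant $\theta>0$ we obtain the running time
\[
\tilde O\!\left(n^{\bom(\sigma+\xi)+\theta\xi}\cdot(m/n^2)^\theta\right),\qquad\xi=O(\theta^{2/3}\ln^2(1/\theta)).
\]
At $\sigma=1/2$ the first factor loses about $\theta^{4/3}$ in the exponent, while the second gains $\theta\delta$.

We have not computed the universal constants in these bounds, and the savings are small. We claim no improvement for $\mu=2$, or for $\sigma$ well above $1/2$.

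\subsection{A Consequence for Sparse Matrix Multiplication}

Let $M$ be the total number of nonzero entries in two Boolean matrices and in their product. By~\eqref{eq:curve}, the algorithm of Abboud, Bringmann, Fischer and K\"unnemann~\cite{ABFK24} computes the product in $M^{4/3+o(1)}$ time, and it would be no faster if $\omega=2$. They proved that beating $4/3$ is equivalent to solving a certain triangle problem in subquadratic time, and they put forward a hypothesis under which this is impossible. That problem reduces to $S\times V$-direachability with $\sigma=1/2$ and $\mu=3/2$. Hence the hypothesis is false, and the exponent is below $4/3$ (Corollary~\ref{cor:bmm}).

\subsection{Our Techniques}

A fast matrix multiplication algorithm applies a fixed identity, which we call a \emph{scheme}, recursively. Each recursive call receives a linear combination of blocks of the adjacency matrix. A combination of $w$ blocks is on average at most $w$ times as dense as the matrix itself. We therefore charge such a call $w^\theta$ instead of $1$. In Section~\ref{sec:alg} we show that a scheme of small total charge yields a reachability algorithm that gains a factor $(m/n^2)^\theta$.

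The main task is to find such schemes (Section~\ref{sec:schemes}). By Strassen's duality, this amounts to bounding certain numerical invariants of tensors, called \emph{characters}. The proofs in~\cite{Ope26,Uzn26} bound ordinary characters by splitting products of polynomials, and they change bases freely. For us, each elementary change of basis on the side of the adjacency matrix may cost a factor $2^\theta$. These losses are at least of the order of the gain we are after.

Our key lemma shows that such a change is much cheaper if the value of the tensor is spread almost additively over its coordinates. We then prove that polynomial products have this property, at every scale, for the characters that matter near $\sigma=1/2$. Some loss remains in each step, so we cannot pass to infinitesimal steps as in~\cite{Uzn26}. Instead we grow the polynomials by a factor $e^\eta$ at a time, in a staggered order whose discretization error is only $O(\eta^2)$. Balancing the two errors gives $\eta\approx\theta^{1/3}$.

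\medskip\noindent\textbf{Related Work.}
The idea of going below $n^2$ by pruning a recursive matrix multiplication is due to Alman and Vassilevska Williams~\cite{AV26}. They compute a sparse set of entries of an $n\times n^\sigma\times n$ product in subquadratic time for $\sigma<0.1204$, and ask whether other identities can handle larger $\sigma$. Majdoddin~\cite{Maj26} reached $\sigma<0.1722\ldots$. Their problem is the transpose of the product we need, so the new part of our range begins at that value. Both papers analyse specific identities of Sch\"onhage.

Divide and conquer along a topological order is classical~\cite{FM71,Mun71}. That reachability from $S$ costs no more than one dense product of the corresponding shape is the result of~\cite{KP26,SXY26}. The separation argument in Lemma~\ref{lem:sep} and the two splittings in Lemma~\ref{lem:growth} are adapted from~\cite{Ope26}, in the form given in~\cite{Uzn26}. Pass~\cite{Pas26} gives a related generalization of the second splitting. Without its error term, Lemma~\ref{lem:key} is the symmetric case of Uzna\'nski's constraint on characters. Lemma~\ref{lem:shear} is inspired by the proofs that Kronecker powers are not rigid~\cite{AW17,Alm21}, and Lemma~\ref{lem:tail} by the proof of the Chernoff bound in~\cite{SSS95}. The only non-elementary result that our main theorem uses without proof is Strassen's duality (Theorem~\ref{thm:strassen}).

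\section{Preliminaries}

\textbf{Graph Notation.} Digraphs have no parallel edges, and $m\ge1$. The \emph{reachability matrix} is the $|S|\times n$ Boolean matrix whose entry $(s,v)$ is $1$ iff there is a path, possibly empty, from $s$ to $v$. We work on a word RAM with $O(\log n)$-bit words, and $\tilde O$ hides factors polylogarithmic in $n$.

\medskip\noindent\textbf{Matrix Notation.} We write $B[*,I]$ for the columns of $B$ indexed by $I$. An interval $[a,b)$ always consists of integers, and a sum over $u<a$ starts at $u=0$.

\subsection{Matrix Multiplication Schemes and Boolean Matrix Product}\label{sec:prelimschemes}

The Boolean product $B\star A$ of two $0/1$ matrices marks the nonzero entries of the integer product $BA$. It therefore suffices to compute the latter.

\begin{definition}
For integers $d\ge1$ and $q\ge2$, a \emph{$(d,q)$-scheme} is an identity
\[
\mathrm{MM}(d,q):=\sum_{k<d}\ \sum_{i,j<q}x_{ki}\,y_{kj}\,z_{ij}=\sum_{t}a_t(x)\,b_t(y)\,c_t(z),
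\]
where $a_t,b_t,c_t$ are finitely many complex linear forms. Let $|c_t|$ be the number of nonzero coefficients of $c_t$. For $0<\theta<1$, the \emph{$\theta$-cost} of the scheme is $\sum_t|c_t|^\theta$.
\end{definition}

Cut $B$ into $d\times q$ blocks and $A$ into $q\times q$ blocks. Comparing the coefficients of $y_{kj}$ shows that block $(k,j)$ of $BA$ is a fixed linear combination of the products $a_t(B)\,c_t(A)$.

The schemes with a given number of terms and given zero coefficients are the solutions of a polynomial system over $\mathbb Q$. By the Nullstellensatz, we may assume without raising the cost that all coefficients lie in a fixed number field. Its elements are stored as rational vectors of constant length. When a fixed scheme is applied to $0/1$ matrices to depth $O(\log n)$, all denominators divide a power of one fixed integer, and all numbers have $O(\log n)$ bits. Each arithmetic operation thus takes $\tilde O(1)$ time.

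\section{Recursive \texorpdfstring{$S\times V$}{S x V}-Direachability}\label{sec:alg}

Throughout this section we fix $0<\theta<1$, an exponent $\psi\ge2$, and a $(d,q)$-scheme with
\begin{equation}\label{eq:good}
\sum_t|c_t|^\theta\le q^\psi\qquad\text{and}\qquad dq\le q^{\psi-2\theta}.
\end{equation}

\subsection{Multiplying by a Sparse Matrix}

Algorithm~\ref{alg:mult} multiplies a dense $d^h\times q^h$ matrix $B$ by a nonzero $q^h\times q^h$ matrix $A$, given as a list of its nonzero entries. It rotates the blocks so that the dense ones are not used too often, and it skips every call whose sparse operand vanishes.

\begin{algorithm}[ht]
\caption{Multiply$(B,A)$}\label{alg:mult}
\begin{algorithmic}[1]
\If{$h=0$} \Return $BA$ \EndIf
\State Cut $B$ and $A$ into blocks. Let $m_{ij}$ be the number of nonzero entries of $A_{ij}$.
\State For $u,v\in\mathbb Z_q$, let $m_t(u,v)$ be the sum of $m_{i+u,j+v}$ over the $z_{ij}$ that occur in $c_t$.
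\State Choose $u,v$ that minimize $\sum_tm_t(u,v)^\theta$.\label{ln:shift}
\State Set $B'_{ki}=B_{k,i+u}$ and $A'_{ij}=A_{i+u,j+v}$.
\For{each $t$ with $c_t(A')\ne0$}
\State Compute Multiply$(a_t(B'),c_t(A'))$.
\EndFor
\State Assemble $B'A'$, rotate its block columns back by $v$, and \Return the result.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:mult}
If $A$ has side $N=q^h=O(n)$ and $m\ge1$ nonzero entries, then Algorithm~\ref{alg:mult} computes $BA$ in $\tilde O(m^\theta N^{\psi-2\theta})$ time.
\end{lemma}
\begin{proof}
Correctness follows from $(B'A')_{kj}=(BA)_{k,j+v}$. Define the \emph{potential} of a call with parameters $m,N$ as $m^\theta N^{\psi-2\theta}$. The average of $m_t(u,v)$ over all $u,v$ is $|c_t|m/q^2$. By concavity, the chosen pair satisfies
\[
\sum_tm_t(u,v)^\theta\le\sum_t(|c_t|m/q^2)^\theta\le m^\theta q^{\psi-2\theta}.
\]
The matrix $c_t(A')$ has side $N/q$ and at most $m_t(u,v)$ nonzero entries. Hence the total potential of the children of a call is at most the potential of the call. (It suffices to minimize in line~\ref{ln:shift} up to a factor $1+1/\log n$. This takes $\tilde O(1)$ time and loses a constant factor over all levels.)

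Apart from its recursive calls, a call takes $\tilde O(m+(dq)^h)$ time. We have $m\le m^\theta N^{2-2\theta}$ because $m\le N^2$, and $(dq)^h\le N^{\psi-2\theta}$ by~\eqref{eq:good}. So this time is within a factor $\tilde O(1)$ of the potential. Summing over the $O(\log n)$ levels proves the lemma.
\end{proof}

\subsection{From Products to Reachability}

Let $h=\lceil\log_qn\rceil$, and suppose that $|S|\le d^h$. We contract the strongly connected components, add isolated vertices until there are $N=q^h$ vertices, and sort them topologically. We maintain a $d^h\times N$ Boolean matrix $R$. Initially the row of a source has a single $1$, at the component of that source, and unused rows are zero. We then run Algorithm~\ref{alg:sweep} on the interval of all vertices, and expand the components.

\begin{algorithm}[ht]
\caption{Sweep$(I)$}\label{alg:sweep}
\begin{algorithmic}[1]
\If{$|I|=1$} \Return \EndIf
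\State Cut $I$ into consecutive intervals $I_1,\dots,I_q$ of equal length.
\For{$i$ from $1$ to $q$}
\State Sweep$(I_i)$.
\State Let $A$ be the $I\times I$ adjacency matrix of the edges from $I_i$ to $I_{i+1}\cup\dots\cup I_q$.
\If{$A\ne0$} $R[*,I]\gets R[*,I]\vee(R[*,I]\star A)$. \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

An entry of $R$ becomes $1$ only if a corresponding path exists. Moreover, every edge $(u,v)$ is processed exactly once, after the call Sweep$(\{u\})$ and before the call Sweep$(\{v\})$. By induction along the topological order, column $v$ is correct when Sweep$(\{v\})$ is called.

At depth $j$ there are at most $q^{j+1}$ matrices $A$, each of side $q^{h-j}$ and with at most $m$ nonzero entries. For each of them we divide the rows of $R[*,I]$ into $d^j$ groups and apply Lemma~\ref{lem:mult} to every group. By~\eqref{eq:good}, depth $j$ takes time
\[
\tilde O\big(q^{j+1}d^j\,m^\theta(N/q^j)^{\psi-2\theta}\big)=\tilde O(m^\theta n^{\psi-2\theta}).
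\]
The contraction, the distribution of the edges among the calls, and the initialization and output take $\tilde O(m+(dq)^h)$ time, which is within the same bound. This proves the following theorem.

\begin{theorem}\label{thm:alg}
If a $(d,q)$-scheme satisfies~\eqref{eq:good} and $d\ge q^\sigma$, then $S\times V$-direachability with $|S|\le n^\sigma$ can be solved deterministically in $\tilde O(n^\psi(m/n^2)^\theta)$ time.
\end{theorem}

\section{Schemes of Small Cost}\label{sec:schemes}

In this section we prove that schemes satisfying~\eqref{eq:good} exist with $\psi$ very close to $\bom(\sigma)$.

\subsection{Tensors and Characters}

A \emph{tensor} is a complex trilinear form $T=\sum_lz_lT_l(x,y)$. Its three sets of variables are its \emph{legs} $X,Y,Z$, and the bilinear forms $T_l$ are its \emph{slices}. We put $T|_I=\sum_{l\in I}z_lT_l$. The direct sum $\oplus$ adds tensors on disjoint variables. The Kronecker product $\otimes$ has variables indexed by pairs. We write $\unit k=\sum_{l<k}x_ly_lz_l$.

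\begin{definition}
We write $T'\le T$ if $T'$ is obtained from $T$ by replacing each $x$-variable by a linear form in $x$-variables, each $y$-variable by a linear form in $y$-variables, and each $z$-variable by a scalar multiple, possibly zero, of a \emph{single} $z$-variable.
\end{definition}

The last requirement is the only difference from the usual restriction order. If we identify $T$ and $T'$ whenever $T\le T'\le T$, tensors form a commutative semiring under $\oplus$ and $\otimes$. The order respects both operations, $\unit k\le\unit{k'}$ holds iff $k\le k'$, and a tensor $T\neq0$ with $k$ monomials satisfies $\unit1\le T\le\unit k$. Hence the following theorem applies.

\begin{theorem}[Strassen~\cite{Str88}; see {\cite[Chapter 2]{Zui18}}]\label{thm:strassen}
Let $\mathcal R\supseteq\mathbb N$ be a commutative semiring with a preorder that respects addition and multiplication and induces the usual order on $\mathbb N$. Assume that for all $a$ and all $b\ne0$ there is a $k\in\mathbb N$ with $a\le kb$. Call a monotone semiring homomorphism $\lambda:\mathcal R\to\mathbb R_{\ge0}$ a \emph{character}. If $\lambda(a)\le\lambda(b)$ for every character, then for every $\gamma>1$ there are integers $N\ge1$ and $1\le k\le\gamma^N$ with $a^N\le kb^N$.
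\end{theorem}

Let $B_X(k)=x\sum_{l<k}y_lz_l$, define $B_Y(k)$ and $B_Z(k)$ symmetrically, and let $D_k=xy\sum_{l<k}z_l$. On each of these four families a character is a nondecreasing, completely multiplicative function of $k$, with values in $[1,k]$. Therefore
\[
\lambda(B_i(k))=k^{p_i}\quad(i=X,Y,Z),\qquad\lambda(D_k)=k^{\theta_\lambda},
\]
for some $p_X,p_Y,p_Z,\theta_\lambda\in[0,1]$. We abbreviate $p=p_Z$ and $r=(p_X+p_Y)/2$, and call $\lambda(T)$ the \emph{value} of $T$. Since $\mathrm{MM}(d,q)=B_X(q)\otimes B_Y(q)\otimes B_Z(d)$, we have
\begin{equation}\label{eq:mm}
\lambda(\mathrm{MM}(d,q))=q^{2r}d^{\,p}.
\end{equation}
Note that $B_i(k)\otimes T$ is a sum of $k$ copies of $T$ that share leg $i$ and are otherwise disjoint. We will use four simple facts.
\begin{enumerate}
\item[(F1)] $\lambda(T+T')\le\lambda(T)+\lambda(T')$, because $T+T'\le T\oplus T'$.
\item[(F2)] If $T'$ arises from $T$ by replacing each $z$-variable by a combination of at most $k$ $z$-variables, then $T'\le D_k\otimes T$. Thus $\lambda(T')\le k^{\theta_\lambda}\lambda(T)$.
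\item[(F3)] $p_X,p_Y\ge1-p$. Indeed, $B_X(k)\otimes B_Z(k)=\sum_{u,v}x_vy_{uv}z_u\ge\unit k$, and likewise for $Y$.
\item[(F4)] Give the variables integer weights such that every monomial of $T$ has nonnegative total weight. Then the part $T_0$ of weight zero satisfies $\lambda(T_0)\le\lambda(T)$.
\end{enumerate}
To see (F4), multiply each variable of weight $w$ by $t^w$. This gives a polynomial $T(t)$ with $T(0)=T_0$ and with $T(t)\le T$ for $t\ne0$. By interpolation, $T_0^{\otimes N}$ is a linear combination of $O(N)$ tensors $T(t)^{\otimes N}$ with $t\ne0$. Now apply (F1), take $N$-th roots, and let $N\to\infty$.

Until the end of Section~\ref{sec:recurrence}, we fix a number $\theta>0$ below a sufficiently small universal constant, and a character $\lambda$ with $\theta_\lambda\le\theta$. We put
\[
\Lambda=\ln(1/\theta),\qquad\zeta=\theta\Lambda^2(p+\theta).
\]
The constants in $O(\cdot)$ are universal. In particular, they depend neither on $\theta$ nor on $\lambda$.

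\subsection{The Price of a Change of Basis}

The $z$-variables of $T^{\otimes N}$ are indexed by words of length $N$. Our first lemma is a Chernoff bound for values.

\begin{lemma}\label{lem:tail}
Suppose that $\lambda(T)\le M$ and $\lambda(T|_I)\le\beta M$, where $M>0$. Let $j=(\beta+u)N\le N$ be an integer, with $u>0$. Then the part of $T^{\otimes N}$ on the words with exactly $j$ letters in $I$ has value at most $4Ne^{-u^2N/4}M^N$.
\end{lemma}
\begin{proof}
Let $i=\lfloor uN/2\rfloor$. Draw $\lceil N\binom Ni/\binom ji\rceil$ independent uniformly random $i$-sets of positions. A fixed $j$-set contains none of them with probability at most $e^{-N}$. As there are at most $2^N$ such $j$-sets, there is an outcome in which each contains a drawn set. Assign each word to a drawn set on which all its letters are in $I$. The words assigned to one set form a tensor that is $\le(T|_I)^{\otimes i}\otimes T^{\otimes(N-i)}$. By (F1), the value in question, divided by $M^N$, is at most
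\[
2N\frac{\binom Ni}{\binom ji}\beta^i\le2N\Big(\frac{\beta N}{j-i}\Big)^i\le2N\Big(\frac{\beta}{\beta+u/2}\Big)^i\le2Ne^{-ui/2}\le4Ne^{-u^2N/4}.
\]
The last two steps use $\beta+u\le1$.
\end{proof}

\begin{definition}
Let $I,J$ be disjoint sets of $z$-indices, $\pi:I\to J$ a bijection, and $c$ a scalar. A \emph{shear with source $I$} replaces $z_l$ by $z_l+cz_{\pi(l)}$ for all $l\in I$. Equivalently, it adds $cT_l$ to the slice $T_{\pi(l)}$.
\end{definition}

By (F2), a shear increases the value by a factor of at most $2^\theta$. The next lemma improves on this when (F1) is nearly tight.

\begin{lemma}\label{lem:shear}
Let $T'$ arise from $T$ by a shear with source $I$, and let $I^c$ be the complement of $I$. Suppose that $\lambda(T)\le M$ and $\lambda(T'|_I)+\lambda(T'|_{I^c})\le(1+\varepsilon)M$, where $M>0$ and $\varepsilon\ge0$. Then
\[
\lambda(T')\le M\exp(\theta\Lambda\varepsilon+2\theta^2\Lambda^2).
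\]
\end{lemma}
\begin{proof}
We may assume that $M':=\lambda(T')>M$. Note that $T|_I=T'|_I$, and put $\beta=\lambda(T|_I)/M$. Then $\lambda(T'|_{I^c})\le(1+\varepsilon-\beta)M'$. Fix $v>0$, and call a word of length $N$ \emph{good} if it has at least $(\beta-\varepsilon-v)N$ letters in $I$. By Lemma~\ref{lem:tail} for $T'$ and $I^c$, the part of $T'^{\otimes N}$ on the other words has value at most $4N(N+1)e^{-v^2N/4}M'^N$. Hence, for large $N$, the part on the good words has value at least $M'^N/2$.

This part is obtained from $T^{\otimes N}$ by a substitution. The variable of a word is replaced by a combination of the good words that result from applying $\pi$ to some of its letters in $I$. If the word has $(\beta+u)N$ letters in $I$, where $u$ may be negative, then at most $(u+\varepsilon+v)N$ letters can be changed. So the number of variables in the combination is at most
\[
\sum_{i\le(u+\varepsilon+v)N}\binom Ni\le(1+\theta)^N\theta^{-(u+\varepsilon+v)N}.
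\]
Split $T^{\otimes N}$ according to the number of letters in $I$. Applying (F1), (F2) and Lemma~\ref{lem:tail} (or the trivial bound $M^N$ when $u\le0$), we get
\[
\frac{M'^N}2\le4N(N+1)M^N\max_u\exp\Big(N\big[\theta^2+\theta\Lambda(u+\varepsilon+v)-\max\{u,0\}^2/4\big]\Big).
\]
For all $u$ we have $\theta\Lambda u-\max\{u,0\}^2/4\le\theta^2\Lambda^2$. Take $N$-th roots, let $N\to\infty$, and then let $v\to0$.
\end{proof}

\subsection{Polynomial Products}

Let $(i,j,k)$ be an ordering of the three legs, and denote their variables by $\alpha,\beta,\gamma$, respectively. The tensor
\[
C_{ij}(a,b)=\sum_{u<a}\sum_{v<b}\alpha_u\beta_v\gamma_{u+v}
\]
describes the product of two polynomials with $a$ and $b$ coefficients. Note that $C_{ij}(a,b)=C_{ji}(b,a)$. After negating the indices of the $x$- or the $y$-variables if necessary, it takes the form
\begin{equation}\label{eq:normal}
\sum_{u\in A,\ v\in B,\ u+v\in\Gamma}x_uy_vz_{u+v}.
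\end{equation}
Here $A,B,\Gamma$ are intervals with lengths between $\min\{a,b\}$ and $a+b-1$, and $\Gamma\subseteq A+B$.

A \emph{run of width $w$} is a sequence of bilinear forms $\sum_{u<w}f_u(x)g_{l-u}(y)$, for $l$ in an interval, where the $f$'s and $g$'s are arbitrary linear forms, possibly zero. A \emph{double run} is a termwise sum of two runs. By~\eqref{eq:normal}, consecutive slices of $C_{ij}(a,b)$ form a run of any width $w\ge a+b$. We now show that shears of such tensors are cheap, with a bound that does not grow with $a$ and $b$.

\begin{lemma}\label{lem:cheap}
Let $K=C_{ij}(a,b)$ have $d$ slices, where $\min\{a,b\}\ge\theta^{-2}$ and $\theta^5\le a/b\le\theta^{-5}$. Let $T'$ arise from a tensor $T$ by a shear with source $I$. Suppose that $T'$ has at most $2d+2$ slices, and that they can be partitioned into at most four double runs of width $2(a+b)$, one of which is indexed by $I$. Then
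\[
\lambda(T')\le e^{O(\zeta)}\max\{\lambda(T),\,2^{1-p}\lambda(K)\}.
\]
\end{lemma}
\begin{proof}
If $p\Lambda\ge1$, then $\theta\le\zeta$ and (F2) suffices. So let $p\Lambda<1$. Put $g=\lfloor\theta^2\min\{a,b\}\rfloor$ and $\ell=\lfloor\theta\min\{a,b\}\rfloor$. Then $g\ge1$, the ratios $g/\ell$ and $\ell/d$ are $O(\theta)$, and $(a+b)/g\le\theta^{-O(1)}$. We compare both $T'$ and $K$ with
\[
W=\sum_{l<\ell}z_l\sum_{u<g}x_uy_{l-u}.
\]

Cut each double run into pieces of at most $\ell$ consecutive slices, obtaining at most $(2d+2)/\ell+4$ pieces in total. Cutting the range of $u$ into intervals of length $g$ shows that each piece is $\le B_Z(2\lceil2(a+b)/g\rceil)\otimes W$. By (F1),
\begin{equation}\label{eq:upper}
\lambda(T'|_I)+\lambda(T'|_{I^c})\le e^{O(\theta+p\Lambda)}\cdot\frac{2d}\ell\,\lambda(W).
\end{equation}

Next, write $K$ as in~\eqref{eq:normal}, so that $|\Gamma|=d$. Choose $t=\lfloor d/(\ell+2g)\rfloor$ disjoint subintervals of $\Gamma$ of length $\ell+2g-2$. Each of them lies in $A+B$, and so it equals $A'+B'$ for some intervals $A'\subseteq A$ and $B'\subseteq B$ of lengths $g$ and $\ell+g-1$. Devote one copy of $K$ in $B_Z(t)\otimes K$ to each subinterval. In that copy, set to zero the $x$- and $y$-variables outside $A'$ and $B'$. The copies now involve disjoint $z$-variables. Keeping only the middle $\ell$ of the $z$-variables of each subinterval leaves $\unit t\otimes W$. Hence
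\begin{equation}\label{eq:lower}
2^{1-p}\lambda(K)\ge(2t)^{1-p}\lambda(W)\ge e^{-O(\theta+p\Lambda)}\cdot\frac{2d}\ell\,\lambda(W).
\end{equation}
By~\eqref{eq:upper} and~\eqref{eq:lower}, Lemma~\ref{lem:shear} applies with $M=\max\{\lambda(T),2^{1-p}\lambda(K)\}$ and $\varepsilon=O(\theta+p\Lambda)$. For this $\varepsilon$ we have $\theta\Lambda\varepsilon+2\theta^2\Lambda^2=O(\zeta)$.
\end{proof}

We first apply this lemma to the levels of the fast Fourier transform.

\begin{lemma}\label{lem:fft}
For all $i\ne j$ and all $a,b\ge1$, we have $\lambda(C_{ij}(a,b))\le c_\theta(a+b)^{1+O(\zeta)}$, where $c_\theta$ depends only on $\theta$.
\end{lemma}
\begin{proof}
Let $H_L=\sum_{u,v\in\mathbb Z_L}x_uy_vz_{u+v}$. By~\eqref{eq:normal}, $C_{ij}(a,b)\le H_L$ whenever $L\ge2(a+b)$. Also, $\lambda(H_L)\le L^2$. It therefore suffices to prove $\lambda(H_{2L})\le2e^{O(\zeta)}\lambda(H_L)$ for powers of two $L\ge2\theta^{-2}$.

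Let $S_0,\dots,S_{2L-1}$ be the slices of $H_{2L}$. They are the coefficients of $x(t)y(t)$ modulo $t^{2L}-1$, and they form a run of width $2L$. Let $T$ have the slices $P_l=S_l+S_{l+L}$ and $Q_l=S_l-S_{l+L}$, for $l<L$. Choose $\nu\in\mathbb C$ with $\nu^L=-1$. Modulo $t^L-1$, the coefficients of $x(t)y(t)$ are the $P_l$, and those of $x(\nu t)y(\nu t)$ are the $\nu^lQ_l$. Thus $T\le H_L\oplus H_L$.

One shear turns the pairs $(P_l,Q_l)$ into $(P_l,2S_l)$. A second one turns these into $(S_{l+L},2S_l)$, which is $H_{2L}$ up to scaling and renaming. Lemma~\ref{lem:cheap} applies to both shears with $K=C_{XY}(L/2,L/2)$, which has $L-1$ slices. Since $K\le H_L$, the required inequality follows.
\end{proof}

From now on we average over the roles of $X$ and $Y$. Let $T^\top$ be $T$ with these two legs exchanged, and put
\[
\bl(T)=\sqrt{\lambda(T)\lambda(T^\top)},\qquad\bar p_X=\bar p_Y=r,\qquad\bar p_Z=p.
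\]
Then $\bl$ is monotone and multiplicative, it satisfies (F4), and $\bl(B_i(t))=t^{\bar p_i}$.

\begin{lemma}\label{lem:sep}
Let $T_1,T_2$ be nonzero tensors with no common variable outside leg $i$, and let $s=\bar p_i>0$. Then
\[
\bl(T_1+T_2)^{1/s}\ge e^{-O(\zeta)/s}\big(\bl(T_1)^{1/s}+\bl(T_2)^{1/s}\big).
\]
\end{lemma}
\begin{proof}
Let $T=T_1+T_2$, and let $j,k$ be the other two legs. Fix $0\le N_1\le N$, and put $M=\binom N{N_1}$. In the expansion of $T^{\otimes N}$, let $S_0,\dots,S_{M-1}$ be the products with exactly $N_1$ factors $T_1$. Distinct products share no variable outside leg $i$. Hence $S=\sum_hS_h\le T^{\otimes N}$.

Each variable of $S\otimes C_{ij}(M,M)$ is a pair, which we weight as follows. On leg $i$, a pair with second member $\alpha_u$ gets weight $u^2$. On leg $j$, a variable of $S_h$ paired with $\beta_v$ gets weight $h^2+2hv$. On leg $k$, a variable of $S_h$ paired with $\gamma_l$ gets weight $-2hl$. In every monomial $l=u+v$, so its weight is $(u-h)^2$. The part of weight zero is $\bigoplus_h\big(S_h\otimes B_i(M)\big)$. By (F4),
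\[
M^{1+p_i}\lambda(T_1)^{N_1}\lambda(T_2)^{N-N_1}\le\lambda(T)^N\lambda(C_{ij}(M,M)).
\]
Apply Lemma~\ref{lem:fft}, and take the geometric mean with the same inequality for $T^\top$. Since $M\le2^N$, we obtain
\[
\binom N{N_1}^{s}\,\bl(T_1)^{N_1}\bl(T_2)^{N-N_1}\le2c_\theta\,e^{O(\zeta N)}\bl(T)^N.
\]
Raise this to the power $1/s$, sum over $N_1$, take $N$-th roots, and let $N\to\infty$.
\end{proof}

The next lemma bounds from below the value gained by lengthening one polynomial.

\begin{lemma}\label{lem:growth}
Let $(i,j,k)$ be an ordering of the legs with $s=\bar p_i>0$. Let $a,h,h',\Delta\ge\theta^{-2}$ be integers within a factor $1/\theta$ of one another. Put $F(b)=\bl(C_{ij}(a,b))^{1/s}$, $F^*(b)=\bl(C_{ik}(a,b))^{1/s}$ and $D=a+h+h'-1$. Then
\[
F(h+\Delta)\ge e^{-O(\Lambda\zeta)/s}\Big(F(h)+\frac\Delta D\big(F(h)+F^*(h')\big)\Big).
\]
\end{lemma}
\begin{proof}
We show that $F$ is almost concave, and then bound its growth over long distances.

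\begin{claim}\label{clm:concave}
If $h\le b\le\theta^{-5}a$ and $1\le f<b$, then $2F(b)\ge e^{-O(\zeta)/s}\big(F(b+f)+F(b-f)\big)$.
\end{claim}
\begin{proof}
Let $K=C_{ij}(a,b)$ and $c=a+b-1$. Shifting the indices of the second copy by $f$, we write
\[
T=B_i(2)\otimes K=\sum_{u<a}\alpha_u\Big(\sum_{v\in[0,b)}\beta_v\gamma_{u+v}+\sum_{v\in[f,b+f)}\beta'_v\gamma'_{u+v}\Big).
\]
Substitute $\beta_v\mapsto\beta_v-\beta'_v$ for $v\in[f,b)$, and $\gamma'_l\mapsto\gamma'_l+\gamma_l$ for $l\in[f,c)$. Then rename $\beta'_v$ as $\beta_v$ for $v\ge b$, and $\gamma'_l$ as $\gamma_l$ for $l\ge c$. The result is
\[
\sum_{u<a}\alpha_u\Big(\sum_{v\in[0,b+f)}\beta_v\gamma_{u+v}+\sum_{v\in[f,b)}\beta'_v\gamma'_{u+v}+\sum_{\substack{v\in[b,b+f)\\u+v<c}}\beta_v\gamma'_{u+v}\Big).
\]
Give weight $1$ to the unprimed $\beta$'s, weight $-1$ to the unprimed $\gamma$'s, and weight $0$ to all other variables. The part $T_0$ of weight zero consists of the first two sums. These are copies of $C_{ij}(a,b+f)$ and $C_{ij}(a,b-f)$ that share only leg $i$.

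If $i=Z$, both substitutions are allowed by the order $\le$. Otherwise one of them is allowed, and the other, which we perform first, is a shear. It adds a multiple of a run of one copy of $K$ to a run of the other copy. In each copy, the remaining slices form a single run. So Lemma~\ref{lem:cheap} applies, and $\lambda(T)=2^{p_i}\lambda(K)\ge2^{1-p}\lambda(K)$ by (F3). In either case, (F4) gives $\lambda(T_0)\le e^{O(\zeta)}2^{p_i}\lambda(K)$. The same holds with $X$ and $Y$ exchanged, and thus $\bl(T_0)\le e^{O(\zeta)}2^s\,\bl(K)$. Lemma~\ref{lem:sep} completes the proof.
\end{proof}

\begin{claim}\label{clm:tile}
For every integer $\nu\ge1$, we have $F(h+\nu D)\ge e^{-O(\zeta)/s}\big((\nu+1)F(h)+\nu F^*(h')\big)$.
\end{claim}
\begin{proof}
In $C_{ij}(a,h+\nu D)$, partition the $\beta$-indices into intervals $J_t,J'_t$ and the $\gamma$-indices into intervals $\Gamma_t,\Gamma'_t$, where
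\begin{align*}
J_t&=[tD,\,tD+h),&\Gamma_t&=[tD,\,tD+a+h-1)&&(0\le t\le\nu),\\
J'_t&=[tD+h,\,(t+1)D),&\Gamma'_t&=[tD+a+h-1,\,(t+1)D)&&(0\le t<\nu).
\end{align*}
A monomial with $\beta$-index in $J_t$ has its $\gamma$-index in $\Gamma_t$. A monomial with $\gamma$-index in $\Gamma'_t$ has its $\beta$-index in $J'_t$. Give weight $1$ to the variables of each $J'_t$, weight $-1$ to those of each $\Gamma'_t$, and weight $0$ to the rest. Then all monomials have nonnegative weight, and those of weight zero form the blocks $(J_t,\Gamma_t)$ and $(J'_t,\Gamma'_t)$.

Each block $(J_t,\Gamma_t)$ is a copy of $C_{ij}(a,h)$. Each block $(J'_t,\Gamma'_t)$ becomes a copy of $C_{ik}(a,h')$ when both of its intervals are numbered downwards from $(t+1)D-1$. Hence the part of weight zero is the sum of $B_i(\nu+1)\otimes C_{ij}(a,h)$ and $B_i(\nu)\otimes C_{ik}(a,h')$, which share only leg $i$. Apply (F4) and Lemma~\ref{lem:sep}.
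\end{proof}

Choose $t=O(\Lambda)$ with $\theta^{-3}\le2^t<2\theta^{-3}$. Apply Claim~\ref{clm:concave} with $f=2^u\Delta$ and $b=h+f$, for $u=0,\dots,t-1$. This is possible since $b\le2\theta^{-4}a$, and it gives
\[
F(h+\Delta)\ge e^{-O(t\zeta)/s}\big((1-2^{-t})F(h)+2^{-t}F(h+2^t\Delta)\big).
\]
Let $\nu=\lfloor2^t\Delta/D\rfloor$. As $F$ is nondecreasing, Claim~\ref{clm:tile} yields
\[
F(h+\Delta)\ge e^{-O(t\zeta)/s}\big(F(h)+2^{-t}\nu\,(F(h)+F^*(h'))\big).
\]
Finally, $D\le3\Delta/\theta$ implies $2^{-t}\nu\ge(1-3\theta^2)\Delta/D$, and $\theta^2\le\zeta/s$.
\end{proof}

\subsection{Analysis of the Recurrence}\label{sec:recurrence}

We now iterate Lemma~\ref{lem:growth} and compare the resulting rate of growth with Lemma~\ref{lem:fft}.

\begin{lemma}\label{lem:key}
If $r\ge3/5$, then $p\le4r(1-r)+O\big((p+\theta)\,\theta^{2/3}\Lambda^2\big)$.
\end{lemma}
\begin{proof}
We may assume that $p>0$. Put $\eta=\theta^{1/3}\Lambda<1$, $\rho=e^\eta$, and $w=1/(2r)\in[1/2,5/6]$. Define
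\begin{align*}
a_t&=\lfloor\rho^t\rfloor,&b_t&=\lfloor(1/w-1)(\rho^t+\rho^{t-1})\rfloor,\\
U_t&=\bl(C_{XY}(a_t,a_{t-1}))^{1/r},&V_t&=\bl(C_{XZ}(a_t,b_t))^{1/r},
\end{align*}
and let $V'_t=\bl(C_{XZ}(a_t,b_{t+1}))^{1/r}$. We apply Lemma~\ref{lem:growth} three times, with the following parameters, where $\tau=(\rho-1)/(\rho+1)=\tanh(\eta/2)$.
\[
\begin{array}{c|c|c|c|c|c}
(i,j,k)&a&h&h'&\Delta&\lim_{t\to\infty}\Delta/D\\\hline
(X,Y,Z)&a_t&a_{t-1}&b_t&a_{t+1}-a_{t-1}&(\rho-1)w\\
(X,Z,Y)&a_t&b_t&a_{t-1}&b_{t+1}-b_t&(\rho-1)(1-w)\\
(Z,X,Y)&b_{t+1}&a_t&a_t&a_{t+1}-a_t&w\tau/(1-w\tau)
\end{array}
\]
For large $t$, all these lengths exceed $\theta^{-2}$ and are within a factor $O(1/\eta)\le1/\theta$ of one another. Also for large $t$, replacing $\Delta/D$ by its limit loses at most a factor $e^{\zeta}$.

Since $\bl(T)=\bl(T^\top)$, the first application bounds $U_{t+1}$. The second bounds $V'_t$. In the third we have $F=F^*$, and we raise the resulting inequality to the power $p/r$. Altogether, for large $t$,
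\begin{align*}
U_{t+1}&\ge e^{-O(\Lambda\zeta)}\big(U_t+(\rho-1)w(U_t+V_t)\big),\\
V'_t&\ge e^{-O(\Lambda\zeta)}\big(V_t+(\rho-1)(1-w)(U_t+V_t)\big),\\
V_{t+1}&\ge e^{-O(\Lambda\zeta)}\Big(\frac{1+w\tau}{1-w\tau}\Big)^{p/r}V'_t.
\end{align*}
We have $\ln\frac{1+w\tau}{1-w\tau}\ge2w\tau\ge w\eta(1-\eta^2)$. So the power in the last line is at least $\rho^g$, where
\[
g=\frac{pw}r(1-\eta^2).
\]
Thus, entrywise, $\binom{U_{t+1}}{V_{t+1}}\ge e^{-O(\Lambda\zeta)}Q\binom{U_t}{V_t}$ for the positive matrix
\[
Q=\begin{pmatrix}1&0\\0&\rho^g\end{pmatrix}
\begin{pmatrix}1+(\rho-1)w&(\rho-1)w\\(\rho-1)(1-w)&1+(\rho-1)(1-w)\end{pmatrix}.
\]
Its determinant is $\rho^{1+g}$, and its trace is $(1-w)(1+\rho^{1+g})+w(\rho+\rho^g)$. Its eigenvalues are therefore $\rho^{(1+g\pm\phi)/2}$, where $\phi\ge0$ satisfies
\[
\cosh\frac{\eta\phi}2=(1-w)\cosh\frac{\eta(1+g)}2+w\cosh\frac{\eta(1-g)}2.
\]
The function $u\mapsto\cosh\sqrt u$ is increasing and convex for $u\ge0$, as its Taylor coefficients are positive. Hence
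\[
\phi^2\ge(1-w)(1+g)^2+w(1-g)^2=(1+g)^2-4wg.
\]
In other words, $(1+g+\phi)/2$ is at least the larger root of $u^2-(1+g)u+wg$.

The larger eigenvalue of $Q$ has a positive eigenvector, so $U_t+V_t$ is at least a positive constant times $\big(e^{-O(\Lambda\zeta)}\rho^{(1+g+\phi)/2}\big)^t$. By Lemma~\ref{lem:fft}, it is at most a constant times $\rho^{t(1+O(\zeta))/r}$. Neither constant depends on $t$. Letting $t\to\infty$, we get
\[
(1+g+\phi)/2\le\kappa:=1/r+c_1\Lambda\zeta/\eta
\]
for a universal constant $c_1>0$. The quadratic is then nonnegative at $\kappa$, that is,
\[
\kappa(\kappa-1)\ge g(\kappa-w)\ge\frac g{2r}=\frac{p(1-\eta^2)}{4r^3}.
\]
Here $\Lambda\zeta/\eta=(p+\theta)\eta^2=O(1)$, so the left-hand side is $(1-r)/r^2+O((p+\theta)\eta^2)$. Multiplying by $4r^3$ and substituting $\eta^2=\theta^{2/3}\Lambda^2$ proves the lemma.
\end{proof}

\subsection{From Characters to Schemes}

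It remains to apply duality. We use three elementary properties of the function $\bom$ defined in~\eqref{eq:curve}. It is nondecreasing, it satisfies $\bom(\sigma)\ge\sigma+5/4$ for $\sigma\le1$, and
\begin{equation}\label{eq:max}
\bom(\sigma)=\max_{0\le r\le1}\big(2r+4\sigma r(1-r)\big).
\end{equation}
The maximum is attained at $r=1$ if $\sigma\le1/2$, and at $r=1/2+1/(4\sigma)$ otherwise.

\begin{theorem}\label{thm:scheme}
There are universal constants $C\ge1$ and $\theta_0>0$ with the following property. For $0<\theta\le\theta_0$ and $0\le\sigma\le1$, put
\[
\xi=C\theta^{2/3}\ln^2(1/\theta),\qquad\psi=\bom(\sigma+\xi)+\theta\xi.
\]
Then there is a $(d,q)$-scheme with $d\ge q^\sigma$ that satisfies~\eqref{eq:good}.
\end{theorem}
\begin{proof}
Let $\psi'=\psi-\theta\xi/2$. We first show that every character with $\theta_\lambda\le2\theta$ satisfies
\begin{equation}\label{eq:charbound}
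2r+\sigma p\le\psi'.
\end{equation}
If $r<3/5$, then $2r+\sigma p\le6/5+\sigma\le\bom(\sigma)$. Otherwise we apply Lemma~\ref{lem:key} with $2\theta$ in place of $\theta$. For a sufficiently large $C$, it gives $(1-\xi/8)p\le4r(1-r)+\theta\xi/8$. We take $\theta_0\le1/10$ so small that $\xi\le1$. Then $\sigma\le(\sigma+\xi)(1-\xi/8)$ and $\sigma+\xi\le2$. Hence $\sigma p\le4(\sigma+\xi)r(1-r)+\theta\xi/4$, and~\eqref{eq:charbound} follows from~\eqref{eq:max}.

Choose an integer $q_0$ with $q_0^{\theta\xi/2}\ge18$ and $q_0^{1/20}\ge2$. Put
\[
d_0=\lceil q_0^\sigma\rceil,\qquad R=\lceil2q_0^{\psi'}\rceil,\qquad w=\lceil R^{1/\theta}\rceil,\qquad P=\unit R\oplus D_w.
\]
Every character satisfies $\lambda(\mathrm{MM}(d_0,q_0))\le\lambda(P)=R+w^{\theta_\lambda}$. Indeed, if $\theta_\lambda\le2\theta$, then the left-hand side is at most $R$, by~\eqref{eq:mm} and~\eqref{eq:charbound}. If $\theta_\lambda>2\theta$, then it is at most $q_0^3\le R^2\le w^{\theta_\lambda}$. By Theorem~\ref{thm:strassen}, there are $N\ge1$ and $k\le2^N$ with
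\[
\mathrm{MM}(d_0^N,q_0^N)\le\unit k\otimes P^{\otimes N}.
\]
The right-hand side is a direct sum that has $k\binom NjR^{N-j}$ copies of $D_{w^j}$, for each $0\le j\le N$. The substitution turns each copy of $D_{w^j}$ into one term $a_t(x)b_t(y)c_t(z)$ with $|c_t|\le w^j$. With $d=d_0^N$ and $q=q_0^N$, we obtain a $(d,q)$-scheme of $\theta$-cost at most
\[
k(R+w^\theta)^N\le(6R)^N\le(18q_0^{\psi'})^N\le q^\psi.
\]
Finally, $q^\sigma\le d\le q^{\sigma+1/20}\le q^{\psi-1-2\theta}$, because $\psi\ge\sigma+5/4$ and $\theta\le1/10$.
\end{proof}

\begin{remark}
The proof does not exhibit the scheme. However, the scheme is a finite object that depends only on $\theta$ and $\sigma$, so a single algorithm serves all $n$.
\end{remark}

\section{Analysis for Graphs with \texorpdfstring{$m=O(n^{2-\delta})$}{Subquadratically Many} Edges}

Theorems~\ref{thm:alg} and~\ref{thm:scheme} together give the general trade-off.

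\begin{theorem}\label{thm:tradeoff}
Fix $0<\theta\le\theta_0$ and $0\le\sigma\le1$, and let $\xi=C\theta^{2/3}\ln^2(1/\theta)$. On digraphs with $n$ vertices and $m$ edges, $S\times V$-direachability with $|S|\le n^\sigma$ can be solved deterministically in time
\[
\tilde O\big(n^{\bom(\sigma+\xi)+\theta\xi}\,(m/n^2)^\theta\big).
\]
\end{theorem}

Now let $m=O(n^{2-\delta})$, where $0<\delta\le1$. Put $L=\ln(e/\delta)\ge1$ and $\theta=c\,\delta^3/L^{12}$, for a small universal constant $c\le\theta_0$. Then $\ln(1/\theta)\le(15+\ln(1/c))L$, and so
\[
\frac{\xi^2}{\theta\delta}=\frac{C^2\theta^{1/3}\ln^4(1/\theta)}{\delta}\le C^2c^{1/3}\big(15+\ln(1/c)\big)^4\le\frac1{32}
\]
once $c$ is small enough. Since $\theta\le\delta$, this also gives $\xi\le\delta/4$.

Take $\sigma=1/2+\xi$. For $u\ge0$ we have $\bom(1/2+u)=2+u^2/(1/2+u)\le2+2u^2$. The exponent in Theorem~\ref{thm:tradeoff} is therefore at most
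\[
2+8\xi^2+\theta\xi-\theta\delta\le2-\theta\delta/2.
\]
As $\theta\delta/2\le\xi$, we have proved our main theorem.

\begin{theorem}\label{thm:main}
There is a universal constant $c>0$ for which the following holds. Fix $0<\delta\le1$, and let
\[
\epsilon=\frac{c\,\delta^4}{2\ln^{12}(e/\delta)}.
\]
There is a deterministic algorithm that, given an $n$-vertex digraph with $O(n^{2-\delta})$ edges and a set $S$ of at most $n^{1/2+\epsilon}$ sources, solves $S\times V$-direachability in $\tilde O(n^{2-\epsilon})$ time.
\end{theorem}

We end with the consequence for sparse Boolean products.

\begin{cor}\label{cor:bmm}
For some $\epsilon'>0$, the Boolean product of two matrices can be computed deterministically in $O(M^{4/3-\epsilon'})$ time, where $M$ is the total number of nonzero entries in the input and the output.
\end{cor}
\begin{proof}
In the problem $\textsc{AE-Triangle}(n_1,n_2,n_3,m)$ we are given a tripartite graph with at most $m$ edges, whose parts $V_1,V_2,V_3$ have sizes at most $n_1,n_2,n_3$. We must decide, for each edge between $V_1$ and $V_3$, whether it lies in a triangle. Let $\mu_0$ be the solution of $\omega(\mu_0)=1+2\mu_0$. By~\cite[Section 1.2]{ABFK24}, the following two statements are equivalent for deterministic algorithms:
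\begin{enumerate}
\item Sparse Boolean products take $O(M^{1+\mu_0/(1+\mu_0)-\epsilon'})$ time, for some $\epsilon'>0$.
\item $\textsc{AE-Triangle}(n^{\mu_0},n,n,n^{1+\mu_0})$ takes $O(n^{1+2\mu_0-\epsilon''})$ time, for some $\epsilon''>0$.
\end{enumerate}
By~\eqref{eq:curve}, $\mu_0=1/2$. To prove the second statement, direct the edges from $V_1$ to $V_2$ and from $V_2$ to $V_3$, and set aside the edges between $V_1$ and $V_3$. Such an edge $(u,v)$ lies in a triangle iff $v$ is reachable from $u$. Theorem~\ref{thm:main}, with $\delta=1/2$ and $S=V_1$, decides this for all of them in $\tilde O(n^{2-\epsilon})$ time.
\end{proof}

\end{document}
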